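\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb,enumerate}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fS}{\mathfrak{S}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Syl}{Syl}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
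\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\tw}[1]{{}^{#1}\!}
\let\al=\alpha
\let\eps=\epsilon
\let\la=\lambda
\let\si=\sigma
\let\vhi=\varphi

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmA}{Theorem}
\newtheorem{conjA}[thmA]{Conjecture}
\newtheorem{corA}[thmA]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{The picky conjecture for primes $p\ge11$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the picky conjecture of Moret\'o and Rizo, in its strong global form,
for all primes $p\ge11$ and all finite groups with no composition factor
$\PSU_{2n+1}(p^f)$ or, when $p=11$, $J_4$. Both exceptions are necessary. This
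follows from a theorem on arbitrary finite groups: at those picky elements which
we call robust, the irreducible characters of the group and of a Sylow normaliser
have the same non-zero values up to sign. For this we reduce the question to
simple groups, for every odd prime, and solve it there for $p\ge11$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the local determination of character values of finite groups.
Let $G$ be a finite group, $p$ a prime and $P\in\Syl_p(G)$. An element $x\in P$
is \emph{picky} if no other Sylow $p$-subgroup contains it. We write
$\Irr^x(G)=\{\chi\in\Irr(G)\mid\chi(x)\ne0\}$. For picky elements, Moret\'o and
Rizo have proposed an answer to Alperin's problem of reading off character values
from $p$-local subgroups (see \cite{Mo26}):

\begin{conjA}[Moret\'o--Rizo]\label{conj:picky}
 If $x\in P$ is picky in $G$, there is a bijection
 $\Irr^x(G)\to\Irr^x(N_G(P))$, $\chi\mapsto\chi^*$, with
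 \begin{enumerate}[\rm(1)]
  \item $\chi(1)_p=\chi^*(1)_p$, and
  \item $\QQ(\chi(x))=\QQ(\chi^*(x))$.
 \end{enumerate}
\end{conjA}

The \emph{strong} form of the conjecture replaces (2) by $\chi(x)=\pm\chi^*(x)$,
and the \emph{global} form asks for one bijection that serves all picky elements.
Characters of $p'$-degree are non-zero at every $p$-element, so for groups with a
picky element the conjecture refines the McKay conjecture, now a theorem of
Cabanes and Sp\"ath \cite{CS26}. It is the picky case of the conjecture on
subnormalisers investigated by Malle \cite{Ma25}.

The published evidence concerns particular classes of groups. Malle \cite{Ma25}
classified picky elements in groups of Lie type and checked several families in
the defining characteristic. Malle and Schaeffer Fry \cite{MSF} treated
quasi-simple groups of Lie type at the other primes, and Mart\'inez Madrid
\cite{MM} the symmetric groups. Moret\'o, Navarro and Rizo \cite{MNR} proved the
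strong form for $p$-solvable groups when $p$ is odd; see also \cite{So26}. The
simple groups with trivial intersection (TI) Sylow subgroups and, by computations
of Breuer, the sporadic groups are covered in \cite{Mo26}. There the strong form
is shown to fail in a few cases, among them $\PSU_3(p^f)$, and $J_4$ for $p=11$.

Our results concern arbitrary finite groups. An automorphism $y$ of $p$-power
order of a finite group $X$ normalises some $Q\in\Syl_p(X)$. We say that $y$ is
\emph{picky on $X$} if it normalises no other Sylow $p$-subgroup, and \emph{robust
on $X$} if $yc$ is picky on $X$ for all $c\in Q'$, acting by conjugation. A picky
element of $G$ is \emph{robust} if it is robust on every chief factor of $G$.
Chief factors with abelian Sylow $p$-subgroups impose no restriction.

\begin{thmA}\label{thm:main}
 Let $G$ be a finite group, $p\ge11$, $P\in\Syl_p(G)$, and $\cP$ the set of robust
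 elements of $G$ in $P$. There are a bijection
 $$\bigcup_{x\in\cP}\Irr^x(G)\longrightarrow\bigcup_{x\in\cP}\Irr^x(N_G(P)),
   \qquad\chi\mapsto\chi^*,$$
 and signs $\eps_\chi$ such that $\chi(1)_p=\chi^*(1)_p$ and
 $\chi(x)=\eps_\chi\chi^*(x)$ for all $x\in\cP$.
\end{thmA}

\begin{corA}\label{cor:main}
 Let $p\ge11$. Assume that $G$ has no composition factor $\PSU_{2n+1}(p^f)$ with
 $n,f\ge1$ and, if $p=11$, no composition factor $J_4$. Then every picky
 $p$-element of $G$ is robust. In particular, Conjecture~\ref{conj:picky} holds
 for $G$ in its strong global form.
\end{corA}

No group can be removed from this list, by Breuer's result for $J_4$ and by
Proposition~\ref{prop:GU} below. Corollary~\ref{cor:main} also gives, for picky
elements of these groups, the equality of $p$-parts of values asked for in
\cite[\S1]{Ma25}. Robustness is essential to the proof. Clifford theory leads to
subgroups of $G$, and these may well have unitary composition factors when $G$ has
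none. Robustness, however, passes to subgroups and quotients. This allows us to
reduce to a condition on simple groups (Definition~\ref{def:good}), which adds
character values to the inductive McKay condition of Isaacs, Malle and Navarro
\cite{IMN07}:

\begin{thmA}\label{thm:red}
 Let $p$ be odd. If all non-abelian simple groups of order divisible by $p$
 involved in $G$ are good for $p$, then the conclusion of Theorem~\ref{thm:main}
 holds for $G$.
\end{thmA}

We verify the condition for $p\ge11$, using the classification of finite simple
groups and the bijections built in the proof of the McKay conjecture. We do not
settle the primes $p\le7$, and we make no claim about
Conjecture~\ref{conj:picky} in its weak form at elements that are not robust, nor
about elements that are not picky.

Section~\ref{sec:basic} contains the formal properties of robust elements and the
Clifford theory we need, and Section~\ref{sec:red} the proof of
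Theorem~\ref{thm:red}. Sporadic and alternating groups are treated in
Section~\ref{sec:alt}. Groups of Lie type follow in Section~\ref{sec:def} for the
defining prime and in Section~\ref{sec:nondef} for the other primes, where we also
complete the proofs of the main results.

\section{Basic observations}\label{sec:basic}

From now on $p$ is an odd prime.

\subsection{Picky and robust elements}

\begin{lem}\label{lem:picky}
 Let $x\in P\in\Syl_p(G)$, and assume in {\rm(a)--(c)} that $x$ is picky.
 \begin{enumerate}[\rm(a)]
  \item If $x^g\in P$ then $g\in N_G(P)$. In particular $C_G(x)\le N_G(P)$.
  \item If $x\in T\le G$ then $P\cap T$ is the only Sylow $p$-subgroup of $T$
   containing $x$, and $N_T(P\cap T)=T\cap N_G(P)$.
  \item The image of $x$ in any quotient of $G$ is picky.
  \item If $G=X\rtimes P$, then $x$ is picky if and only if $C_X(x)=C_X(P)$.
 \end{enumerate}
\end{lem}

\begin{proof}
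Part (a) is clear. Any $p$-subgroup containing $x$ lies in $P$, which with (a)
gives (b). For (c), apply (b) to the preimage of a Sylow $p$-subgroup containing
the image of $x$. In (d), for $k\in X$ we have $x^k\in P$ if and only if $x^k=x$,
and $N_X(P)=C_X(P)$.
\end{proof}

\begin{lem}\label{lem:robust}
 \begin{enumerate}[\rm(a)]
  \item If $y$ is picky (robust) on $X$, it is so on every $y$-stable section.
  \item A robust element of $G$ is robust in every subgroup containing it, and has
   robust image in every quotient.
  \item Let $y$ permute the factors of $X=S_1\times\dots\times S_n$. Then $y$ is
   picky (robust) on $X$ if and only if, for each $i$, the first power of $y$
   stabilising $S_i$ is picky (robust) on $S_i$.
 \end{enumerate}
\end{lem}

\begin{proof}
Being picky on $X$ means being picky in $X\rtimes\langle y\rangle$. If $X_1\le X$
is $y$-stable, its $y$-stable Sylow subgroup is thus $Q\cap X_1$, and
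$(Q\cap X_1)'\le Q'$. So (a) follows from Lemma~\ref{lem:picky}(b),(c), applied to
the elements $yc$. By the Jordan--H\"older theorem, a chief factor of $T\le G$ is
$T$-isomorphic to a $T$-stable section of a chief factor of $G$, whence (b). In
(c), a $y$-stable Sylow subgroup of $X$ amounts to a choice, in one factor $S_i$
from each orbit, of a Sylow subgroup $Q_i$ stable under the relevant power of $y$.
Replacing $y$ by $yc$ with $c\in Q'$ multiplies that power by an arbitrary element
of $Q_i'$.
\end{proof}

For $Z\unlhd G$, $\la\in\Irr(Z)$ and $\cS\subseteq G$, let $\Val(G|\la,\cS)$ be the
multiset of pairs $(\chi(1)_p,\{\pm\chi|_\cS\})$, where $\chi$ runs over the
members of $\Irr(G|\la)$ with $\chi|_\cS\ne0$. An equality of two such multisets
persists when $\cS$ is replaced by a subset.

\subsection{Links}
The following is a convenient form of Sp\"ath's central isomorphisms of character
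triples (see \cite[Ch.~10]{Na18}). Let $M\le K$, and let $A$ be either a group
containing $M$ that acts on $K$, extending the conjugation action and normalising
$M$, or a group of automorphisms of $K$ stabilising $M$ and containing the group
$\Inn_M$ of automorphisms induced by $M$. Let $\theta\in\Irr(K)$ and
$\psi\in\Irr(M)$ be $A$-invariant, afforded by $V$ and $V'$. For $a\in A$ there are
$T_a\in\GL(V)$ and $T_a'\in\GL(V')$, unique up to scalars, which induce $a$ on the
operators from $K$ and $M$ respectively.

A \emph{link} for $(\theta,\psi)$ on $A$ is a representation $\rho$ of $A$ on
$\Hom(V',V)$ of the form $\rho(a)f=T_af{T_a'}^{-1}$ for suitable such $T_a,T_a'$,
in which each $m\in M$ acts by $f\mapsto mfm^{-1}$. It determines the pair
$(T_a,T_a')$ up to a common scalar. The link is \emph{exact at $a$} if
$\tr T_a=\pm\tr T_a'$. A character \emph{vanishes at $a$} if it is not fixed by $a$
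or its intertwiner has trace zero. For $a$ induced by $m\in M$ these conditions
read $\theta(m)=\pm\psi(m)$ and $\theta(m)=0$. The inductive McKay condition asks
for an equivariant bijection together with links.

Let $\cS\subseteq A$ be a union of classes of $p$-elements. A \emph{matching} for
$(K,M,A,\cS)$ is an $A$-equivariant bijection $\Omega:\cX\to\cY$ between subsets
$\cX\subseteq\Irr_{p'}(K)$ and $\cY\subseteq\Irr_{p'}(M)$ such that
\begin{enumerate}[\rm(1)]
 \item each $(\theta,\Omega(\theta))$ has a link on $A_\theta$ which is exact on
  $\cS\cap A_\theta$, and
 \item all irreducible characters of $K$ and $M$ outside $\cX$ and $\cY$ vanish on
  $\cS$.
\end{enumerate}
It is enough to check (1) on representatives of the $A$-orbits.

\begin{lem}\label{lem:auto}
 Let $Q\in\Syl_p(K)$, $M=N_K(Q)$ and $\Inn_M\le A\le\Aut(K)_Q$. Let
 $\Omega:\Irr_{p'}(K)\to\Irr_{p'}(M)$ be an $A$-equivariant bijection.
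 \begin{enumerate}[\rm(a)]
  \item If $\theta$ and $\Omega(\theta)$ lie over the same character of $Z(K)$ and
   $H^2(A_\theta/\Inn_M,\CC^\times)=1$, then they have a link on $A_\theta$.
  \item If $x\in Q$ is picky, $\Omega$ preserves values at $x$ up to sign, and
   $\Irr^x(M)=\Irr_{p'}(M)$, then $\Irr^x(K)=\Irr_{p'}(K)$.
 \end{enumerate}
\end{lem}

\begin{proof}
In (a), $\Hom(V',V)$ is a module for $\Inn_M=M/Z(K)$. The operators
$f\mapsto T_af{T_a'}^{-1}$ extend it to a projective representation whose factor
set comes from $A_\theta/\Inn_M$, and so can be made trivial. Part (b) is the second
orthogonality relation, as $C_K(x)=C_M(x)$.
\end{proof}

\begin{lem}\label{lem:up}
 Let $K\unlhd G$, $G=KH$, $M=K\cap H$ and $Z\le H\cap Z(G)$. If $(K,M,H,\cS)$ has a
 matching whose links are trivial on $Z$, then
 $\Val(G|\la,\cS)=\Val(H|\la,\cS)$ for all $\la\in\Irr(Z)$.
\end{lem}

\begin{proof}
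Let $\theta\in\cX$ and $\psi=\Omega(\theta)$. For $x\in\cS\cap H_\theta$ we may scale
$T_x$, and with it $T_x'$, to have $p$-power order. Then $\tr T_x\equiv\theta(1)$ and
$\tr T_x'\equiv\psi(1)$ modulo a prime above $p$. As $p$ is odd and both degrees are
prime to $p$, the sign $\eps$ in $\tr T_x=\eps\tr T_x'$ does not depend on $x$.

Choose a projective representation $g\mapsto T_g$ of $G_\theta$ associated with
$\theta$. The link gives a projective representation $h\mapsto T_h'$ of $H_\theta$
associated with $\psi$, with the same factor set and the same scalars on $Z$. By
Clifford theory, $\Irr(G|\theta)$ and $\Irr(H|\psi)$ consist of the characters
$\chi,\chi^*$ induced from $T\otimes D$ and $T'\otimes D$, where $D$ runs over the
irreducible projective representations of $G_\theta/K\cong H_\theta/M$ with the
inverse factor set. They have the same $p$-part of degree and the same central
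character on $Z$. As $G=KH$, for $x\in\cS$ we have
$$\chi(x)=\sum_{h\in H/H_\theta,\ x^h\in H_\theta}\tr T_{x^h}\,\tr D(x^h)=\eps\chi^*(x).$$
The same formula shows that irreducible characters lying over no member of $\cX$,
respectively $\cY$, vanish on $\cS$.
\end{proof}

\section{The reduction to simple groups}\label{sec:red}

\begin{defn}\label{def:good}
 Let $S$ be a non-abelian simple group of order divisible by $p$, with universal
 covering group $K$. Let $Q\in\Syl_p(K)$ and $M=N_K(Q)$. For
 $\Inn_M\le A\le\Aut(K)_Q$ let $\cS_A$ be the set of $p$-elements of $A$ that are
 picky in $A$ and robust on $S$. We call $S$ \emph{good for $p$} if
 $(K,M,A,\cS_A)$ has a matching whenever $A/\Inn_M$ has a normal Sylow
 $p$-subgroup.
\end{defn}

Theorem~\ref{thm:red} is the case $Z=1$ of the following.

\begin{thm}\label{thm:rel}
 Let $Z\unlhd G$ and let $\la\in\Irr(Z)$ be $G$-invariant. Assume that all
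 non-abelian simple groups of order divisible by $p$ involved in $G/Z$ are good for
 $p$. Let $P\in\Syl_p(G)$, $H=ZN_G(P)$, and let $\cP$ be the set of elements of
 $PZ$ with robust image in $G/Z$. Then $\Val(G|\la,\cP)=\Val(H|\la,\cP)$.
\end{thm}

\begin{proof}
We use induction on $|G:Z|$, and may assume $H<G$. Lemma~\ref{lem:robust}(b) will be
used without comment.

\emph{Step 1: We may assume that $Z$ is central.}
Choose a projective representation of $G$ associated with $\la$ whose factor set has
finite order. It yields a finite central extension $G^*$ of $G/Z$, a character
$\la^*$ of its kernel, and bijections $\Irr(G^*|\la^*)\to\Irr(G|\la)$ and
$\Irr(H^*|\la^*)\to\Irr(H|\la)$ (see \cite[Ch.~11]{Is76}). Both are given by
multiplying with the trace of that projective representation. So we may replace $G$
by $G^*$. Now $H=N_G(P)$, and it suffices to consider the $p$-elements in $\cP$.

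\emph{Step 2: Let $L/Z$ be a minimal normal subgroup of $G/Z$. We may assume
$G=LH$.} Put $G_1=LH$ and let bars denote images modulo $L$. Consider a $G$-orbit in
$\Irr(L|\la)$. If no element of $\cP$ fixes a member of it, the characters of $G$ and
$G_1$ above it vanish on $\cP$. Otherwise let $\theta$ be a member fixed by an element
of $\cP$, and $T=G_\theta$. By Lemma~\ref{lem:picky}(b), $\bar P\cap\bar T$ is a Sylow
subgroup of $\bar T$ with normaliser $\bar G_1\cap\bar T$.

Let $x\in\cP$ and $x^g\in T$. Then $\bar x^{gt}\in\bar P$ for some $t\in T$, so
$g\in HT$ by Lemma~\ref{lem:picky}(a). Hence $x$ fixes no $G$-conjugate of $\theta$
outside its $G_1$-orbit, and for $\eta\in\Irr(T|\theta)$ we have
$$\eta^G(x)=\sum_{h\in H/(H\cap T),\ x^h\in T}\eta(x^h).$$
The same formula holds for induction from $G_1\cap T$ to $G_1$, and
$|G:T|_p=|G_1:G_1\cap T|_p$. The inductive hypothesis for $(T,L,\theta)$ gives
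$\Val(T|\theta,\cP\cap T)=\Val(G_1\cap T|\theta,\cP\cap T)$. Summing over the orbits,
the Clifford correspondence yields $\Val(G|\la,\cP)=\Val(G_1|\la,\cP)$. If $G_1<G$ we
conclude by induction. So $G=LH$, and then $L/Z$ is not a $p$-group.

\emph{Step 3: The case when $L/Z$ is a $p'$-group.}
This step is modelled on the $p$-solvable case \cite{MNR}. Let $K=O_{p'}(L)$, so
$G=KH$ and $M=K\cap H=C_K(P)$. For $x\in\cP$ we have $C_K(x)=M$ by
Lemma~\ref{lem:picky}(d). By the Glauberman correspondence, $x$ and $P$ thus fix the
same set $\cX$ of irreducible characters of $K$, and define the same bijection
$\Omega:\cX\to\Irr(M)$. For $\theta\in\cX$ and $\psi=\Omega(\theta)$ there is a link
$\rho$ on $H_\theta$, by the theorem of Dade and Turull \cite{Tu08} (see also
\cite[Thm~5.13]{NS14}). Its degree is prime to $p$, so after twisting with a linear
character of $H_\theta$ of $p$-power order we may assume that $\det\rho$ is trivial
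on $P$.

Let $\hat\theta$ be the extension of $\theta$ to $KP$ whose determinant is trivial on
$P$. As $P$ centralises $M$, comparing determinants shows that for $x\in P$ we may
take $T_x'=1$ and $T_x$ from a representation affording $\hat\theta$. In particular
$\rho$ is trivial on $Z$. For $x\in\cP$ we have $\hat\theta(x)=\pm\psi(1)$ by
\cite[Thm~13.6]{Is76}, so $\rho$ is exact at $x$. Now Lemma~\ref{lem:up} applies.

\emph{Step 4: The case when $L/Z\cong S^n$, with $S$ non-abelian simple of order
divisible by $p$.} Here $K=L'$ is a central product of quasi-simple groups
$K_1,\dots,K_n$, permuted transitively by $H$. Put $Q=P\cap K$, $M=N_K(Q)$ and
$H_1=N_G(Q)=MH<G$. By induction it suffices to show
$\Val(G|\la,\cS)=\Val(H_1|\la,\cS)$, where $\cS$ is the set of $M$-conjugates of
elements of $\cP$.

Let $\hat K,\hat Q,\hat M$ be the groups attached to $S=K_1/Z(K_1)$ in
Definition~\ref{def:good}, with $\hat Q$ lying over $P\cap K_1$. Let
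$A\le\Aut(\hat K)$ be induced by $N_{H_1}(K_1)$, and $R\le A$ by $N_P(K_1)$. As
$P\unlhd H$, the image of $R$ is a normal Sylow subgroup of $A/\Inn_{\hat M}$. The
action of $H_1$ lifts to $\hat K^n$ and gives a homomorphism $H_1\to A\wr\fS_n$.

We claim that for $x\in\cS$ all cycle products of the image of $x$ lie in $\cS_A$. Up
to conjugacy, such a cycle product is the automorphism $y$ of $K_1$ induced by the
first power stabilising $K_1$ of some $x\in\cP$. It is robust on $S$ by
Lemma~\ref{lem:robust}(c). The group $W=MZ/QZ=W_1\times\dots\times W_n$ has order
prime to $p$, and $C_W(x)=C_W(P)$ by Lemma~\ref{lem:picky}. If $c\in C_{W_1}(y)$, the
product of the $\langle x\rangle$-conjugates of $c$ is fixed by $x$, hence by $P$, so
$c$ is fixed by $R$. By Lemma~\ref{lem:picky}(d), $y$ is picky in $A$, as claimed.

Let $\Omega:\cX\to\cY$ be a matching for $(\hat K,\hat M,A,\cS_A)$. Transport the link
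of one member of each $A$-orbit to the others along coset representatives. This gives,
for all $a\in A$ and $\theta\in\cX$, maps
$\Hom(V'_\theta,V_\theta)\to\Hom(V'_{a\theta},V_{a\theta})$ of the form
$f\mapsto Tf{T'}^{-1}$, compatible with composition. Taking tensor products, with
$\fS_n$ permuting the factors, we obtain links on the stabilisers in $A\wr\fS_n$ for
the product bijection $\cX^n\to\cY^n$. The trace of an operator permuting tensor
factors is the product, over its cycles, of the traces of the cycle products. By the
claim, these links are exact on $\cS$, and all other characters vanish on $\cS$. Since
$\Omega$ preserves central characters, this restricts to a matching for
$(K,M,H_1,\cS)$, with links trivial on $Z$. We conclude by Lemma~\ref{lem:up}.
\end{proof}

\section{Sporadic and alternating groups}\label{sec:alt}

For the rest of the paper, $p\ge11$. We keep the notation $K,Q,M$ of
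Definition~\ref{def:good}, also for other quasi-simple groups $K$.

\subsection{Cyclic Sylow subgroups and sporadic groups}

\begin{lem}\label{lem:cyclic}
 Let $K$ be quasi-simple with $p\nmid|Z(K)|$, or $K=\tw2F_4(2)$. Assume that $Q\ne1$
 is cyclic and TI, and that $\Out(K)$ is cyclic or $\fS_3$. Then there is an
 $\Aut(K)_Q$-equivariant bijection $\Irr_{p'}(K)\to\Irr(M)$, with links, which
 preserves values on $Q\setminus\{1\}$ up to sign.
\end{lem}

\begin{proof}
Let $C=C_K(Q)$. The blocks of positive defect, both of $K$ and of $M$, are labelled by
the $M$-orbits of characters $\xi\in\Irr(C/Q)$. By Dade's theorem \cite{Da66}, such a
block has $|M_\xi:C|$ non-exceptional characters and exceptional characters labelled by
the $M_\xi$-orbits of $\mu\in\Irr(Q)\setminus\{1\}$. Their values at
$1\ne x\in Q$ are
$$\pm|M:M_\xi|\,\xi(1)\qquad\text{and}\qquad\pm\xi(1)\sum_{m\in M/C}\mu(x^m)$$
respectively. If there is only one orbit of $\mu$, these agree up to sign. Otherwise
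automorphisms permute the exceptional characters as they permute the pairs
$(\xi,\mu)$, so these correspond equivariantly. By \cite[Thm~1.1]{KS16} there is an
equivariant bijection $\Irr_{p'}(K)\to\Irr(M)$ preserving the orbit of $\xi$. (For
$\tw2F_4(2)$ all automorphisms are inner.) Cancelling the exceptional characters from
this isomorphism of permutation actions, we find that the non-exceptional characters
correspond equivariantly too. Links exist by Lemma~\ref{lem:auto}(a).
\end{proof}

\begin{prop}\label{prop:spor}
 Let $S$ be sporadic, the Tits group, or of Lie type with an exceptional Schur
 multiplier, and let $p$ divide $|S|$. Then $S$ is good for $p$. Picky automorphisms
 are robust on $S$ unless $S=J_4$ and $p=11$.
\end{prop}

\begin{proof}
By \cite{Atl}, $\Out(S)$ has order at most $3$ or is $\fS_3$, and $|Q|=p$ unless
$S=J_4$ with $p=11$, or $S$ is the Monster with $p\in\{11,13\}$. If $|Q|=p$, use
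Lemmas~\ref{lem:cyclic} and~\ref{lem:auto}(b). In the three remaining cases $K=S$ and
$\Out(S)=1$, and $Q$ is abelian or extraspecial of order $p^3$. Robust elements lie
outside $Q'$, so the characters of $M$ of degree divisible by $p$ vanish on them.
Breuer has verified the strong global conjecture for the Monster
\cite[Thm~2.7]{Mo26}. For $J_4$, the set $Q\setminus Q'$ is a single $M$-class, at which
the strong conjecture holds by \cite[Thm~3.2]{Mo26}. These bijections are matchings.

For the Monster and $p=13$, the centre $Q'$ of $Q$ lies in the normal $p$-subgroup of a
subgroup $13^2{:}4L_2(13).2$ containing $Q$. So a picky $x$ lies outside $Q'$, and then
$xQ'$ is a $Q$-class. Thus $x$ is robust.
\end{proof}

\subsection{Alternating groups}
For the non-spin characters of $\fS_n$, the comparison of values in the next proof is
due to Mart\'inez Madrid \cite{MM}.

\begin{prop}\label{prop:alt}
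 For $n\ge p$ the group $\fA_n$ is good for $p$, and picky automorphisms are robust on
 it.
\end{prop}

\begin{proof}
The group $K$ has index $2$ in a double cover $X$ of $\fS_n$, which induces all its
automorphisms. Let $N=N_X(Q)$, and let $n=\sum a_ip^i$ be the $p$-adic expansion. If
$x\in Q$ is picky, then $C_X(x)\le N$ has a normal Sylow $p$-subgroup, so $x$ has $a_i$
cycles of length $p^i$ for each $i$. Hence the picky elements form one $N$-class.
Moreover $|C_Q(x)|=|Q:Q'|$. So $xQ'$ is a $Q$-class, $x$ is robust, and the characters
of $M$ and $N$ of degree divisible by $p$ vanish at $x$.

Fix a character of $Z(K)$ and consider only characters above it. If an irreducible
character $\chi$ of $X$ or $N$ is fixed by $\sgn$, let $\delta_\chi$ be the difference
of its two constituents on $K$, respectively $M$. By Lemma~\ref{lem:auto} it suffices
to find a bijection $\Irr_{p'}(X)\to\Irr_{p'}(N)$ that commutes with $\sgn$ and
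preserves $\chi(x)$ and $\delta_\chi(x)$ up to sign. We use the McKay equalities for $X$
and $K$, proved blockwise by Michler and Olsson \cite{MO90}.

First let $n=p^i>1$, and write $N_i$ for $N$. The characters in $\Irr_{p'}(X)$ are
labelled by hooks, respectively by strict partitions with at most two parts. There are
$p^i$ of them, and exactly one is fixed by $\sgn$. By the two McKay equalities the same
holds for $N_i$. The values at $x$ of these characters of $N_i$ are non-zero integers
whose squares sum to $p^i$, so they are $\pm1$. By orthogonality, the one fixed by
$\sgn$ has $|\delta(x)|^2=p^i$. For $i=0$ we have one character, which we count as fixed
by $\sgn$.

In general $N$ is the preimage of $\prod_i(N_i/Z(K))\wr\fS_{a_i}$. Its characters of
$p'$-degree are labelled by families of partitions $(\la^{i,j})$ with
$\sum_j|\la^{i,j}|=a_i$. Here $j$ runs over the $p^i$ characters of $N_i$ just found,
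and $j=0$ denotes the one fixed by $\sgn$. In the spin case, the characters of $N$ and
the indices $j$ are taken up to multiplication with $\sgn$, and $\la^{i,0}$ is strict
(see \cite{MO90}). Indeed, in that case the Clifford algebra of the inertia quotient
$\fS_a$ over the $a$-th power of a supermodule of $N_i$ is the spin group algebra of
$\fS_a$ for $j=0$, and the ordinary group algebra otherwise.

Put $\nu(\chi)=\sqrt2\,\chi(x)$ for spin characters not fixed by $\sgn$, and
$\nu(\chi)=\chi(x)$ otherwise. This normalisation is multiplicative for twisted
products. Clifford theory therefore gives
\begin{equation}\label{eq:nu}
 \nu(\chi)=\pm\prod_i a_i!\prod_j\frac{d_j(\la^{i,j})}{|\la^{i,j}|!}.
\end{equation}
Here $d_j(\mu)=f_\mu$ in the non-spin case, while in the spin case
$d_0(\mu)=2^{(|\mu|-\ell(\mu))/2}g_\mu$ and $d_j(\mu)=2^{|\mu|/2}f_\mu$ for $j\ne0$. As
usual, $f_\mu$ and $g_\mu$ count standard and standard shifted tableaux.

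For $X$, remove the longest cycles, of length $p^i$ say, by the Murnaghan--Nakayama or
the Morris rule \cite{Ol93}. A non-zero value requires $a_i$ successive removals of
$p^i$-hooks, respectively $p^i$-bars. These correspond to removals of nodes from the
quotient $(\la^{i,j})_j$, and all removal sequences have the same sign \cite{MO88,Ol93}.
In terms of $\nu$, the coefficient of a bar in the Morris rule is $\pm1$ if the bar is a
part $p^i$, and $\pm\sqrt2$ otherwise. Continuing with the core, we see that $\Irr^x(X)$
has the same labels as $\Irr_{p'}(N)$, and that \eqref{eq:nu} holds for $X$. By the
McKay equality, $\Irr^x(X)=\Irr_{p'}(X)$.

This bijection is compatible with $\sgn$. In the spin case, $\chi$ is fixed by $\sgn$ if
and only if $\nu(\chi)\in\ZZ$. In the non-spin case, on both sides $\sgn$ conjugates the
partitions and acts on the indices $j$ by an involution fixing only $0$.

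If some $a_i>1$, then $x$ commutes with an odd element and all $\delta_\chi(x)$ are zero.
Otherwise $\sum|\delta_\chi(x)|^2=\prod_{a_i=1}p^i$ on both sides. This sum is exhausted
by the character with $\la^{i,0}=(1)$ whenever $a_i=1$. For $N$ this follows from
multiplicativity. For $X$ it is the classical formula of Frobenius, respectively Schur,
as the partition in question has diagonal hooks, respectively parts, given by the cycle
type of $x$. The two values $\delta(x)$ are both real if $x$ is real in $K$, and both
purely imaginary otherwise. So they agree up to sign.
\end{proof}

\section{Groups of Lie type for the defining prime}\label{sec:def}

Let $K=\bG^F$, with $\bG$ simple and simply connected of rank $r$ in characteristic $p$,
and $F$ a Frobenius map for an $\FF_q$-structure. Then $Q=U=\bU^F$, and $M=B=UT$ is a
Borel subgroup. We use a regular embedding as in \cite{Sp12}, giving groups
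$\tilde K\ge\tilde B=U\tilde T$ and a group $E$ of field and graph automorphisms with
$\Aut(K)_U=(\tilde B/Z(\tilde K))\rtimes E$. The Sylow $p$-subgroup of $E$ is a cyclic
direct factor. Its subgroup of order $m$ is generated by $\si=F_0|_K$, for a Frobenius
map $F_0$ with $F_0^m=F$. We allow $m=1$, and put $q_0=q^{1/m}$.

We have $U/U'=\prod_{\al\in\Delta}U_\al$, where $\Delta$ is the set of simple roots of
the BN-pair of $K$. Each $U_\al$ is the additive group of a finite field, on which $\si$
acts as a field automorphism of order $m$. We call $u\si$, for $u\in U$, \emph{regular}
if each component of $u$ in $U/U'$ has non-zero trace to the fixed field of $\si$.

\begin{lem}\label{lem:regular}
 An element $y\in U\si$ is robust on $K$ if and only if it is regular, and then
 $yU'[U,\si]$ is a single $U$-class. Unless $K=\SU_{2n+1}(q)$, every picky $y$ is
 regular.
\end{lem}

\begin{proof}
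Let $y=u\si$ be regular. Then $y^m$ is regular unipotent, so $y$ is picky. All elements
of $yU'$ are regular, so $y$ is robust. As $p$ is good, $C_\bU(y^m)$ is connected of
dimension $r$, and $C_U(y)$ is its group of fixed points under the Frobenius map $uF_0$.
Hence $|C_U(y)|=q_0^r=|U:U'[U,\si]|$, which gives the claim on the class.

If the $\al$-component has trace zero, then $yU'$ contains a $U$-conjugate of some
$u_1\si$, with $u_1$ in the unipotent radical $U_1$ of the minimal parabolic subgroup for
$\al$. This normalises at least two Borel subgroups, so $y$ is not robust. Except in
$\SU_{2n+1}(q)$ we have $U'\le U_1$, and then $y$ itself is not picky.
\end{proof}

A linear character $\vhi=\prod_\al\vhi_\al$ of $U$ is \emph{non-degenerate} if all
$\vhi_\al\ne1$. These are permuted transitively by $\tilde T$, and we fix one, $\vhi_0$,
that is $E$-invariant. For $J\subseteq\Delta$ put $\vhi_J=\prod_{\al\in J}\vhi_\al$, and let
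$$\Lambda_\vhi=\sum_{J\subseteq\Delta}(-1)^{|J|}\vhi_J=\prod_\al(1-\vhi_\al).$$
For $X\in\{K,B\}$ and non-degenerate $\vhi$ the following holds.
\begin{itemize}
 \item[$(*)$] Each $\tilde T$-orbit in $\Irr_{p'}(X)$ has exactly one member $\theta$
  with $[\theta_U,\Lambda_\vhi]\ne0$. This multiplicity is $\pm1$, and it is zero for all
  other irreducible characters of $X$.
\end{itemize}
For $K$, note that $\Ind_U^K\Lambda_\vhi$ is the Alvis--Curtis dual of a Gelfand--Graev
character, and that the semisimple characters are those of $p'$-degree (see
\cite[Ch.~8]{Ca85} and \cite{DLM92}). For $B$, a character of $p'$-degree restricts to $U$
as the sum over a $T$-orbit of linear characters, and $(*)$ is immediate. We call
$\theta$ \emph{basic} if $[\theta_U,\Lambda_{\vhi_0}]\ne0$.

By Maslowski and Sp\"ath \cite[\S3]{Sp12} there is a bijection
$\tilde\Omega:\Irr_{p'}(\tilde K)\to\Irr_{p'}(\tilde B)$ that preserves central characters
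and commutes with $E$ and with multiplication by $\Irr(\tilde K/K)$.

\begin{prop}\label{prop:def}
 Simple groups of Lie type in characteristic $p$ are good for $p$.
\end{prop}

\begin{proof}
We construct a matching for $A=\Aut(K)_U$ and all robust $p$-elements. The bijection and
the links are obtained by Sp\"ath's method \cite[Thm~2.12]{Sp12}. We recall it, as we need
to control the choices.

Let $\theta\in\Irr_{p'}(K)$ be basic and $\chi\in\Irr(\tilde K|\theta)$. Let $\psi$ be the
basic constituent of $\tilde\Omega(\chi)_B$. Both restrictions are multiplicity free, so
equivariance gives $\tilde B_\theta=\tilde B_\psi$ and $E_\theta=E_\psi$, and by $(*)$ we have
$A_\theta=(\tilde B_\theta/Z(\tilde K))\rtimes E_\theta$. Thus $\theta^t\mapsto\psi^t$, for
$t\in\tilde T$, defines an $A$-equivariant bijection $\Omega$. Grouping the sets $J$ into
$E$-orbits shows that $\Lambda_{\vhi_0}$ extends to a virtual character of $U\rtimes E$. By
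$(*)$, some virtual character of $K\rtimes E_\theta$ thus contains $\theta$ with
multiplicity $\pm1$. Hence $\theta$ has an extension $\theta'$ to $K\rtimes E_\theta$, and
likewise $\psi$ has an extension $\psi'$ to $B\rtimes E_\theta$.

The Clifford correspondents $\hat\theta,\hat\psi$ of $\chi,\tilde\Omega(\chi)$ extend
$\theta,\psi$ to $\tilde K_\theta,\tilde B_\theta$, and each $e\in E_\theta$ multiplies both
by the same linear character. Writing representations for characters, the operators
$T_{be}=\hat\theta(b)\theta'(e)$ and $T'_{be}=\hat\psi(b)\psi'(e)$ therefore define a link on
$A_\theta$, for any choice of $\theta',\psi'$.

Now let $\si$ be as above, and let $\vhi$ be non-degenerate and $\si$-invariant. For a
$\si$-invariant irreducible character $\eta$ of $X\in\{K,B\}$, with an extension $\eta'$ to
$X\langle\si\rangle$ afforded by $V$, put
$$c(\eta',\vhi)=\frac1{|U|}\sum_{u\in U}\eta'(u\si)\overline{\Lambda_\vhi(u)}
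  =\sum_J(-1)^{|J|}\tr(\si\mid V_{\vhi_J}),$$
where $V_{\vhi_J}$ is the $\vhi_J$-eigenspace. This is an algebraic integer, congruent to
$[\eta_U,\Lambda_\vhi]$ modulo a prime above $p$. The function $\Lambda_\vhi(u)$ is supported
on those $u$ with $u\si$ regular, and there $\eta'(u\si)$ depends only on the traces, by
Lemma~\ref{lem:regular}. So Fourier inversion gives
\begin{equation}\label{eq:fourier}
 \eta'(u\si)=(-1)^{|\Delta|}\sum_\vhi c(\eta',\vhi)\,\vhi(u)\qquad\text{for $u\si$ regular},
\end{equation}
the sum running over the $\si$-invariant non-degenerate $\vhi$.

The sum $\sum_\eta|c(\eta',\vhi_0)|^2$ is the norm of the class function on $X\si$ induced
from $\Lambda_{\vhi_0}$. As regular elements are picky, it is the same for $K$ and for $B$.
For $B$, the number $c(\eta',\vhi_0)$ is a root of unity if $\eta$ is basic and zero
otherwise. So the sum is the number of $\si$-invariant basic characters, which by $\Omega$ is
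the same for both groups. For $K$, each basic $\eta$ has $c(\eta',\vhi_0)\ne0$ by the
congruence. The average of $|c|^2$ over the Galois conjugates of a non-zero cyclotomic
integer $c$ is at least $1$, with equality only for roots of unity. Hence for $K$, too,
$c(\eta',\vhi_0)$ is a root of unity for basic $\eta$ and zero otherwise.

By coprime action, $C_{\tilde T}(\si)$ is transitive on the characters $\vhi$ in
\eqref{eq:fourier}. So characters of degree divisible by $p$ vanish at regular elements. An
element of $C_{\tilde T}(\si)$ that fixes $\eta$ also fixes $\eta'$, as it has order prime to
$p$. For basic $\eta$ we thus obtain
\begin{equation}\label{eq:orbit}
 \eta'(u\si)=(-1)^{|\Delta|}c(\eta',\vhi_0)\sum_\vhi\vhi(u),
\end{equation}
where now $\vhi$ runs over the orbit of $\vhi_0$ under $C_{\tilde T}(\si)_\eta$. This orbit is
the same for $\theta$ and $\psi$.

Finally let $E_0$ be the Sylow $p$-subgroup of $E_\theta$. By what we have shown, the virtual
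character of $E_0$ afforded by $\sum_J(-1)^{|J|}V_{(\vhi_0)_J}$ takes only values of absolute
value $1$, both for $\theta'$ and for $\psi'$. So it is a linear character up to sign. Twisting
$\theta'$ and $\psi'$ with linear characters of $E_\theta$, we can make it constant. Then
\eqref{eq:orbit} gives $\theta'(y)=\pm\psi'(y)$ for all regular $y\in U\si$ and all
$\si\in E_0$ as above, and by Galois conjugation for all generators of $\langle y\rangle$.
Since $UE_0$ is a Sylow $p$-subgroup of $A_\theta$, the link is exact at all robust elements.
\end{proof}

The unitary groups are genuine exceptions in Corollary~\ref{cor:main}. For $n=1$ compare
\cite[\S3]{Mo26}.

\begin{prop}\label{prop:GU}
 Let $G=\GU_{2n+1}(q)$ with $q=p^f$ and $n\ge1$, and let $x\in G$ be unipotent of Jordan
 type $(2n,1)$. Then $x$ is picky, and the strong form of Conjecture~\ref{conj:picky} fails
 at $x$.
\end{prop}

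\begin{proof}
By \cite[Thm~3.2]{Ma25}, $x$ is picky, and exactly one of its components in
$U/U'\cong\FF_{q^2}^n$ is zero. A character of $p'$-degree of the Borel subgroup restricts to
$U$ as the sum of all linear characters with a given support $J$. So its value at $x$ is
$\pm1$ or $\pm(q^2-1)$. The Weil character $g\mapsto-(-q)^{\dim\ker(g-1)}$ of $G$ has
irreducible constituents of degree $(q^{2n+1}+1)/(q+1)$, and their value at $x$ is
$(1-q^2)/(q+1)=1-q$.
\end{proof}

If $n\ge2$ then $x\notin U'$. Taking $\gcd(2n+1,q+1)=1$, we see that
\cite[Conj.~3.3]{Mo26}, which predicts the strong form for picky elements of simple groups
outside $P'$, does not hold as stated.

\section{Groups of Lie type for the non-defining primes}\label{sec:nondef}

Now let $K=\bG^F$, with $\bG$ simple and simply connected in characteristic different from
$p$, where $p$ divides $|K|$. Let $e$ be the order of $q$ modulo $p$, $\bS$ a Sylow $e$-torus,
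$\bC=C_\bG(\bS)$ and $W=N_K(\bS)/\bC^F$. For the Suzuki and Ree groups we use the appropriate
cyclotomic polynomial over $\QQ(\sqrt2)$ or $\QQ(\sqrt3)$. Let $\tilde K=\tilde\bG^F$ come from
a regular embedding, and $\tilde M=N_{\tilde K}(\bS)$. We may assume $M\le N_K(\bS)$. If $Q$ is
abelian, then $Q=\bS^F_p$, $M=N_K(\bS)$ and $p\nmid|Z(K)|$. Otherwise $p$ divides $|W|$, so $K$
is of classical type. For all this see \cite[\S25]{MT11} and \cite[\S5]{Ma07}.

As before, a group of field automorphisms of $p$-power order $m$ is generated by $\si=F_0|_K$,
where $F_0^m=F$, and we put $q_0=q^{1/m}$. Since $q_0\equiv q\pmod p$, we may choose $\bS$ to be
a Sylow $e$-torus for all these $F_0$. Every $p$-subgroup of $\Aut(K)$ is conjugate into the
group induced by $\tilde M\langle\si\rangle$, for $m$ maximal.

\subsection{Non-abelian Sylow subgroups}

\begin{prop}\label{prop:nonab}
 If $Q$ is non-abelian, no automorphism of $p$-power order is picky on $K$.
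\end{prop}

\begin{proof}
Suppose that $y$ is picky on $K$ and normalises $Q$. Then $C_K(y)\le M$. By
\cite[Thm~5.9]{Ma25}, $y$ is not inner. If $y$ is diagonal, then $K=\SL_n(\eps q)$ with
$p\mid\gcd(n,q-\eps)$, and $y$ is induced by a $p$-element of $\GL_n(\eps q)$. As $M$ is
monomial, the prime divisors of $|M|$ divide $q-\eps$ or are at most $p$. If $y$ has an
eigenvalue of order not dividing $q-\eps$, then $|C_K(y)|$ is divisible by a primitive prime
divisor of $(\eps q)^{p^i}-1$ for some $i\ge1$, which is impossible. So $y$ is conjugate into the
diagonal torus. But then it is not picky, since $\fS_n$ has no normal Sylow $p$-subgroup.

So we may assume $y=n\si$, with $n\in\tilde M$ and $m>1$. The relative Weyl groups for $F_0$ and
$F$ have the same order, so $F_0$ centralises $W$. Thus the image $w\in W$ of $n$ is a
$p$-element, and it is picky in $W$. It therefore lies in the image of $Q$. The Sylow
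$p$-subgroups of $W$ are not normal \cite[Prop.~5.7]{Ma25}, so $w\ne1$. As $W$ is a symmetric
group or has index at most $2$ in some $C_d\wr\fS_a$ with $p\nmid d$, the element $w$ has an
eigenvalue of order $p$ on the cocharacter group of $\bS$.

Let $\bS_1\ne1$ be the subtorus defined by the kernel of $\Phi_p(w)$. The order of $\bS_1^{wF_0}$
is a power of $\Phi_{ep}(q_0)$. By Zsigmondy's theorem it contains an element $t$ of prime order
$l\ne p$. On $\bS_1$ we have $(wF_0)^m=F$, so $t\in C_K(y)\le M$. Hence
$[t,Q]\le Q\cap\bS^F_l=1$, and $w$ fixes $t$. Then $\Phi_p(w)$ maps $t$ to $t^p\ne1$, a
contradiction.
\end{proof}

\subsection{Inner automorphisms}
Assume from now on that $Q$ is abelian. Then picky automorphisms are robust. For picky $x\in Q$
we have $C_\bG(x)=\bC$, by \cite[Thms~5.3 and~5.11]{Ma25}.

Let $\tilde\bC=C_{\tilde\bG}(\bS)$, and let $\bC^*\le\bG^*$ be dual to $\tilde\bC\le\tilde\bG$. By
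Malle \cite[\S7]{Ma07}, the characters $\chi$ of $\tilde K$ above $\Irr_{p'}(K)$ are labelled by
certain triples $(s,\mu,\eta)$. Here $s\in{\bC^*}^F$ is semisimple, $\mu$ is a unipotent character
of $\bC_s^F$, where $\bC_s=C_{\bC^*}(s)$, and $\eta$ is an irreducible character of the relative
Weyl group of $(\bC_s,\mu)$ in $\bH=C_{\bG^*}(s)$. The character $\chi$ is the Jordan correspondent
of the unipotent character $\gamma$ of $\bH^F$ labelled by $\eta$ in the $e$-Harish-Chandra series
of $(\bC_s,\mu)$. Let $\xi\in\Irr(\tilde\bC^F)$ be the Jordan correspondent of $(s,\mu)$. Then
$\tilde M_\xi/\tilde\bC^F$ is isomorphic to that relative Weyl group, and Malle's bijection sends
$\chi$ to $\tilde\Omega(\chi)=(\hat\xi\eta)^{\tilde M}$, for an extension $\hat\xi$ of $\xi$ to
$\tilde M_\xi$.

We use the inductive McKay condition in the form in which it was verified. This is by Sp\"ath's
criterion \cite[Thm~2.12]{Sp12}, applied to $\tilde\Omega$ as in \cite[\S6]{CS17a}.

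\begin{thm}[\cite{CS13,MS16,CS17a,CS17b,CS19,CS26}]\label{thm:CS}
 Assume that $K$ is the universal covering group of a simple group, and is not of type $\tw2B_2$,
 ${}^2G_2$ or $\Sp_4(2^f)$. For suitable extensions $\hat\xi$ there is an
 $\Aut(K)_Q$-equivariant bijection $\Omega:\Irr_{p'}(K)\to\Irr_{p'}(M)$, with links, such that
 $\Omega(\theta)$ lies below $\tilde\Omega(\chi)$ whenever $\theta$ lies below $\chi$, and
 $|\tilde K:\tilde K_\theta|=|\tilde M:\tilde M_{\Omega(\theta)}|$.
\end{thm}

For the comparison of values in the next proof see also \cite{MSF}.

\begin{prop}\label{prop:inner}
 There is an $\Aut(K)_Q$-equivariant bijection $\Irr_{p'}(K)\to\Irr(M)$, with links, that
 preserves values up to sign at all picky $x\in Q$. Moreover $\Irr^x(K)=\Irr_{p'}(K)$.
\end{prop}

\begin{proof}
The last claim follows from the first by Lemma~\ref{lem:auto}(b). Lemma~\ref{lem:cyclic} covers
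$\tw2F_4(2)$, the groups with exceptional multiplier, the types $\tw2B_2$ and ${}^2G_2$, and
$\Sp_4(2^f)$ with $Q$ cyclic. For the other groups $\Sp_4(2^f)$, the group $\bC^F$ is a torus of odd
order and $W$ is dihedral of order $8$. If $s\ne1$, at most two characters on either side have label
$s$. They are distinguished by their degrees in $K$, and by their values on involutions in $M$, so are
fixed by the stabiliser of the class of $s$. If $s=1$, field automorphisms act trivially, and the graph
automorphism has on either side one non-trivial orbit, of length $2$ and with $\eta(1)=1$. So the
conclusion of Theorem~\ref{thm:CS} holds here too, with links from Lemma~\ref{lem:auto}(a).

It remains to compare values. By \cite[Thm~3.2]{BMM93}, the Lusztig restriction of $\gamma$ to $\bC_s$
is $\pm\eta(1)$ times the sum of the distinct conjugates of $\mu$. Jordan decomposition preserves
multiplicities in Deligne--Lusztig characters, up to a sign independent of the torus. Moreover, by the
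Sylow theorems for tori in $\bH$, all ${\bG^*}^F$-conjugates of $s$ in $\bC^*$ are conjugate under the
normaliser of $\bC^*$. It follows that ${}^*\!R_{\tilde\bC}^{\tilde\bG}(\chi)$ has the same uniform
projection as
$$\pm\eta(1)\sum_{g\in\tilde M/\tilde M_\xi}\xi^g=\pm\tilde\Omega(\chi)|_{\tilde\bC^F}.$$
Values at semisimple elements depend only on the uniform projection, and
$\chi(x)={}^*\!R_{\tilde\bC}^{\tilde\bG}(\chi)(x)$ as $C_{\tilde\bG}(x)=\tilde\bC$ (see
\cite[\S\S2.7, 3.3]{GM20}). So $\chi(x)=\pm\tilde\Omega(\chi)(x)$. Since $\tilde K=K\tilde\bC^F$ and
$\tilde\bC^F$ centralises $x$, all constituents of $\chi_K$ have the same value at $x$, and likewise for
$\tilde\Omega(\chi)_M$. Both restrictions are multiplicity free, with the same number of constituents.
Hence $\theta(x)=\pm\Omega(\theta)(x)$.
\end{proof}

\subsection{Field automorphisms}
We need a form of Shintani descent (compare \cite{Ka87}) that also applies to $M$ and to extensions of
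$K$. Its proof uses Brauer's characterisation of characters, as in Glauberman's work on coprime action
\cite{Gl68}.

\begin{lem}\label{lem:descent}
 Let $X$ be a finite group with a homocyclic Sylow $p$-subgroup $Q$. Let $\si$ be an automorphism of $X$
 of $p$-power order $m$ that acts on $Q$ as a power map of order $m$. Assume that, for all $U\le Q$, the
 group $C_X(U)$ centralises $Z_U:=C_Q(N_{C_X(U)}(Q))$. Put $X_0=C_X(\si)$, and
 $\Nm(t)=(t\si)^m$ for $t\in Q$.

 Then there is a canonical bijection $\theta\mapsto\theta_0$ from the $\si$-invariant irreducible
 characters of $X$ to $\Irr(X_0)$, and each such $\theta$ has an extension $\theta'$ to
 $X\rtimes\langle\si\rangle$ with
 \begin{equation}\label{eq:descent}
  \theta'(t\si g)=\eps_\theta\,\theta_0(ug),\qquad\eps_\theta=\pm1,
 \end{equation}
 whenever $u\in C_Q(\si)$, $t\in Z_{\langle u\rangle}$ satisfies $\Nm(t)=u$, and $g\in C_{X_0}(u)$ is a
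 $p'$-element. For such $t,u$ we have $C_X(t\si)=C_{X_0}(u)$.
\end{lem}

\begin{proof}
As $p$ is odd, $\Nm$ maps $Q$ onto $Q_0=C_Q(\si)$ with kernel $[Q,\si]$. The same holds for each $Z_U$,
which is a direct factor of $Q$ containing $U$. So two elements of $Z_U\si$ with the same norm are
$Z_U$-conjugate, and the elements of order $m$ in $Q\si$ are $Q$-conjugate to $\si$. By Sylow's theorem
in $X\langle\si\rangle$ it follows that $Q_0\in\Syl_p(X_0)$. Since $\si$ centralises $N_X(Q)/C_X(Q)$,
coprime action on $N_X(Q)/Q$ also gives $N_X(Q)=C_X(Q)N_{X_0}(Q)$. By Burnside's theorem, elements of
$Q_0$ that are conjugate in $X$ are therefore conjugate under $N_{X_0}(Q)$.

For $t,u$ as in the statement, $C_X(t\si)$ lies in $C_X(u)$, which centralises $t$. So
$C_X(t\si)=C_{X_0}(u)$. The $p$-part of an element of $X\si$ is conjugate to some such $t\si$. Hence
$ug\mapsto t\si g$ induces a bijection from the classes of $X_0$ to the $X$-classes in $X\si$ that
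preserves centraliser orders. It defines an isometry $f\mapsto f_0$ from class functions on $X\si$ to
class functions on $X_0$.

Let $f=\theta'|_{X\si}$ for an extension $\theta'$ of $\theta$, and let $\zeta$ be a primitive $m$-th root
of unity. A nilpotent subgroup of $X_0$ is conjugate to some $U\times D$, with $U\le Q_0$ and $D$ a
$p'$-group. Then $D$ centralises $Z_U$, and $f_0$ is given on $U\times D$ by the restriction of $\theta'$
to the coset $Z_U\si\times D$ in $Z_U\langle\si\rangle\times D$. Non-linear irreducible characters of
$Z_U\langle\si\rangle$ vanish on $Z_U\si$. The linear ones have the form $t\si\mapsto\zeta^j\mu(\Nm(t))$
there, with $\mu$ a linear character of $\Nm(Z_U)\ge U$. By Brauer's theorem \cite[Thm~8.4]{Is76}, $f_0$ is
thus a $\ZZ[\zeta]$-linear combination of irreducible characters. It has norm $1$, so it is
$\pm\zeta^j\theta_0$ for some $\theta_0\in\Irr(X_0)$. Changing the extension removes $\zeta^j$. As the
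functions $f$ form an orthonormal basis, $\theta\mapsto\theta_0$ is a bijection.
\end{proof}

Note that $\theta(1)\equiv\theta'(\si)=\pm\theta_0(1)\pmod p$, and that \eqref{eq:descent} with $g=1$ holds
for all $t\in Q$ of norm $u$.

\begin{lem}\label{lem:hyp}
 Let $\si=F_0|_K$, and let $Y$ be a $p'$-group acting on $K$, normalising $Q$ and commuting with $\si$.
 Then Lemma~\ref{lem:descent} applies to $K\rtimes Y$ and to $M\rtimes Y$, with $\si$ acting trivially on
 $Y$.
\end{lem}

\begin{proof}
The eigenvalues of $F_0$ on the cocharacter group of $\bS$ are $q_0$ times roots of unity of order prime to
$p$, and $F_0$ acts semisimply. Exactly one eigenvalue $\kappa$, up to multiplicity, is congruent to $1$
modulo a fixed prime above $p$, and so $\kappa\in\ZZ_p$. Thus $Q$ is a free
$\ZZ_p/(\kappa^m-1)$-module on which $\si$ acts as $\kappa$, of order $m$.

The condition on $Z_U$ is trivial for $M\rtimes Y$, and by the Frattini argument it holds for $K\rtimes Y$
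if it holds for $K$. As $p$ is good and $\bG$ is simply connected, $\bL=C_\bG(U)$ is a Levi subgroup
\cite[Prop.~13.16]{CE04}. Put $L=\bL^F$. By transfer, $|Z_U|=|L:O^p(L)|$. Since $[\bL,\bL]^F$ is generated by
unipotent elements, this index is at most $|Z^\circ(\bL)^F|_p$. Hence $Z_U=Z^\circ(\bL)^F_p$ is central in $L$.
\end{proof}

\begin{prop}\label{prop:nondef}
 Let $S$ be a simple group of Lie type in characteristic different from $p$, of order divisible by $p$. Then
 $S$ is good for $p$, and picky automorphisms are robust on $S$.
\end{prop}

\begin{proof}
By Propositions~\ref{prop:spor} and~\ref{prop:nonab} we may assume that $K$ is the universal covering group and
$Q$ is abelian. Let $A$ be as in Definition~\ref{def:good}. After conjugation it has a Sylow $p$-subgroup
$R=Q\langle\si\rangle$, with $\si=F_0|_K$ of order $m$. If $m=1$ we use Proposition~\ref{prop:inner}, so let $m>1$.

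We first show that each $y\in\cS_A\cap R$ generates $R/Q$. Otherwise $y$ centralises
$D=(\bS^{F_0^p})_{p'}$, and then $[D,\si]\le Z(K)$ by Lemma~\ref{lem:picky}(d). Now $|[D,\si]|$ is the $p'$-part of
$|\bS^{F_0^p}:\bS^{F_0}|$. For the Suzuki and Ree groups, where $Z(K)=1$, this index exceeds $p^{\dim\bS}$ because
$(q_0^p-1)/(q_0+1)>p$, while its $p$-part is at most $p^{\dim\bS}$. For the other groups it is divisible by a
primitive prime divisor $l>p$ of $q_0^{ep}-1$, and $q$ has order $e$ modulo $l$. If $l$ divides $|Z(K)|$, then
$K=\SL_n(\eps q)$ with $n\ge l>p$ and $p\mid q-\eps$, and $Q$ is non-abelian. In either case we have a
contradiction. By Galois conjugation it therefore suffices to consider elements $y=t\si$ that are picky on $K$.

Next, $\Out(S)$ has a normal $p$-complement. So for $a\in N_A(R)$, the element $\si^a$ lies in $Q\si$ and has order
$m$, and hence is $Q$-conjugate to $\si$. By the Frattini argument $A=\Inn_M\,C_A(\si)$. The group $C_A(\si)$ has
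the normal Sylow subgroup $C_Q(\si)\times\langle\si\rangle$. If $Y$ is a complement, then
$A=\Inn_M\langle\si\rangle Y$.

Let $K_0=\bG^{F_0}$ and $M_0=M\cap K_0$, a Sylow $p$-normaliser of $K_0$. Let $\Omega_0$ be the bijection of
Proposition~\ref{prop:inner} for $K_0$. Applying Lemma~\ref{lem:descent} to $K$ and $M$, we define an
$A$-equivariant bijection $\theta\mapsto\psi$ between their $\si$-invariant characters of $p'$-degree by
$\psi_0=\Omega_0(\theta_0)$. If $y=t\si$ is picky on $K$, then $u=\Nm(t)$ is picky in $K_0$, since
$C_{K_0}(u)\le M_0$. So \eqref{eq:descent} gives
\begin{equation}\label{eq:exact}
 \theta'(y)=\pm\theta_0(u)=\pm\psi_0(u)=\pm\psi'(y),
\end{equation}
and it shows that all other irreducible characters of $K$ and $M$ vanish at $y$.

It remains to find a link on $A_\theta$ in which $\theta',\psi'$ give the operators for $\si$. Let $\hat Y$ be a Schur
cover of $Y_\theta$ and $X=K\rtimes\hat Y$. Then $\theta$ and $\psi$ extend to $X$ and $M\rtimes\hat Y$, and by
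coprimeness all their extensions are $\si$-invariant. By \eqref{eq:descent}, descent maps these extensions
bijectively onto the extensions of $\theta_0$ and $\psi_0$. Choose an extension $\hat\theta$ of $\theta$. The link for
$(\theta_0,\psi_0)$ singles out an extension $\hat\psi_0$ of $\psi_0$ which has the same scalars as $\hat\theta_0$ on
$C_{X_0}(K)$. Let $\hat\psi$ be the extension of $\psi$ that descends to it.

By \eqref{eq:descent} with $u=1$, also $\hat\theta$ and $\hat\psi$ have the same scalars on $C_{X_0}(K)$. Their central
characters on the $p'$-group $Z(K)$ are $\si$-invariant and agree on $C_{Z(K)}(\si)$, so are equal. By coprime action
$C_X(K)=Z(K)C_{X_0}(K)$, and so the scalars agree on all of $C_X(K)$. Extend $\hat\theta$ and $\hat\psi$ to include $\si$
as in Lemma~\ref{lem:descent}. The resulting representation of $(M\rtimes\hat Y)\langle\si\rangle$ on $\Hom(V',V)$
factors through $A_\theta$. It is a link, and it is exact on $\cS_A$ by \eqref{eq:exact}.
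\end{proof}

\subsection{Proof of the main results}
By the classification of finite simple groups and Propositions~\ref{prop:spor}, \ref{prop:alt}, \ref{prop:def}
and~\ref{prop:nondef}, every non-abelian simple group of order divisible by $p\ge11$ is good for $p$. So
Theorem~\ref{thm:main} follows from Theorem~\ref{thm:red}.

By Propositions~\ref{prop:spor}, \ref{prop:alt}, \ref{prop:nondef} and Lemma~\ref{lem:regular}, an automorphism that is
picky on such a group $S$ is robust on it, unless $S=\PSU_{2n+1}(p^f)$, or $S=J_4$ and $p=11$. A picky element of $G$ is
picky on every chief factor by Lemma~\ref{lem:robust}(a). Under the hypothesis of Corollary~\ref{cor:main} it is then
robust by Lemma~\ref{lem:robust}(c), and the corollary follows. \qed

\end{document}
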